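\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\EE{\mathbb E}
\def\E{\mathcal E}
\def\D{\mathcal D}
\def\T{\mathcal T}
\def\W{\mathcal W}
\def\H{\mathcal H}
\def\G{\mathcal G}
\def\C{\mathcal C}
\def\Hom{\mathrm{Hom}^{p,q}}
\def\dd{\mathbf d}
\def\ee{\mathrm e}
\def\eps{\varepsilon}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\step#1#2{\par\medskip\noindent{\underline{\it Step~#1.}}\emph{ #2}\par}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Approximation of bi-Sobolev maps in space]{Smooth approximation of bi-Sobolev homeomorphisms in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

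\begin{abstract}
Let $1\le p,q<2$. We prove that every $W^{1,p}$ homeomorphism between bounded open subsets of $\R^3$ with inverse in $W^{1,q}$ is a strong limit of diffeomorphisms whose inverses converge strongly as well. Nothing is assumed on the Jacobian. For bi-Lipschitz maps the same holds with all finite exponents.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the simultaneous approximation of a three-dimensional deformation and of its inverse. Given bounded open sets $\Omega,\Delta\subseteq\R^3$, let $\Hom(\Omega,\Delta)$ be the class of the \emph{bi-Sobolev homeomorphisms} $u$ of $\Omega$ onto $\Delta$, those with $u\in W^{1,p}(\Omega)$ and $u^{-1}\in W^{1,q}(\Delta)$. The main result reads as follows.

\begin{theorem}\label{main}
Let $1\le p,q<2$ and $u\in\Hom(\Omega,\Delta)$. For every $\eps>0$ there is a smooth diffeomorphism $v$ of $\Omega$ onto $\Delta$ such that
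\begin{equation}\label{approx}
\|u-v\|_{L^\infty(\Omega)}+\|u^{-1}-v^{-1}\|_{L^\infty(\Delta)}+\|Du-Dv\|_{L^p(\Omega)}+\|Du^{-1}-Dv^{-1}\|_{L^q(\Delta)}\le\eps\,.
\end{equation}
One can also require $|v-u|<\xi$ for any given positive continuous function $\xi$ on $\Omega$, and hence $v-u\in W^{1,p}_0(\Omega)$. The same holds with a countably piecewise affine homeomorphism in place of the diffeomorphism.
\end{theorem}

The boundaries may be arbitrary, and the Jacobian $J_u$ may even vanish almost everywhere, as happens for some bi-Sobolev maps in space~\cite{DHS}. For a diffeomorphism one has
\[
\int_\Omega|Dv|^p+\int_\Delta|Dv^{-1}|^q=\int_\Omega|Dv|^p+\frac{|\operatorname{cof}Dv|^q}{|J_v|^{q-1}}\,.
\]
For $q>1$ this is an elastic energy which penalizes compression, and the theorem shows that it has no Lavrentiev gap between homeomorphisms and diffeomorphisms. The last stage of the proof also gives the following statement, which has no restriction on the exponents.

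\begin{theorem}\label{bilip}
For every $L\ge1$ there is $L'$ with this property. If $u:\Omega\to\Delta$ is an $L$ bi-Lipschitz homeomorphism, then the conclusions of Theorem~\ref{main} hold for all $1\le p,q<\infty$, and $v$ can be taken $L'$ bi-Lipschitz.
\end{theorem}

One might hope to deduce Theorem~\ref{main} from separate approximations of $u$ and $u^{-1}$, but the two tasks work against each other. Topology provides smooth homeomorphisms near $u$ with no bound on their derivatives. The usual way to lower their energy is to compress the uncontrolled part of the image, and this raises the energy of the inverse.

Uniform approximation of homeomorphisms in dimension three goes back to Moise, Bing and Munkres~\cite{Moise,Bing,Munkres}. Approximation in $W^{1,p}$ is the Ball--Evans problem, which comes from nonlinear elasticity~\cite{Ball}. In the plane it was solved by Iwaniec, Kovalev and Onninen~\cite{IKO} for $p>1$, and by Hencl and Pratelli~\cite{HP} for $p=1$. In dimension $n\ge4$ there are counterexamples for $p<\lfloor n/2\rfloor$~\cite{HV,CHT}. A solution in dimension three is given in two recent preprints of OpenAI~\cite{OA1,OA2}. Both point out that they assert no Sobolev convergence of the inverses. We do not use their results.

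The problem with the inverses was posed in~\cite[Question~4.2]{IKO}; see also the survey~\cite{Hencl}. In the plane, Daneri and Pratelli~\cite{DP} solved it for bi-Lipschitz maps, and Pratelli~\cite{Pratelli} for $p=q=1$. In space, Campbell, D'Onofrio and V\'itek~\cite{CDV} solved it for maps which are already piecewise affine. To our knowledge, Theorem~\ref{main} is the first result for general bi-Sobolev homeomorphisms in a dimension higher than two.

Theorem~\ref{bilip}, the spatial version of the theorem of~\cite{DP}, is much closer to earlier work. Uniform approximation with controlled bi-Lipschitz constants is due to V\"ais\"al\"a~\cite{Vaisala} and Kiikka~\cite{Kiikka}, by a finiteness method of Carleson. A method of the same kind gives forward $W^{1,p}$ approximation of locally bi-Lipschitz maps in~\cite[Section~2]{OA1}. Our proof of Theorem~\ref{bilip} adapts that method.

The threshold $2$ in Theorem~\ref{main} is the codimension of a curve, and our construction stops there. We leave open the case of general maps with $p\ge2$ or $q\ge2$.

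\section{Scheme of the proof and plan of the paper}

We need three classical facts from topology. Here PL, or countably piecewise affine, means affine on the simplices of a locally finite triangulation. The first fact is Alexander's theorem: a PL $2$-sphere in $\R^3$ bounds a PL ball~\cite[Chapter~17]{Moise}. A PL homeomorphism between the boundaries of two PL balls extends by coning. It follows that two PL discs, properly embedded in a PL ball with the same boundary, differ by a PL homeomorphism fixing the boundary of the ball. The other two facts are the following.

\begin{theorem}[\cite{Moise,Bing,Munkres}]\label{moise}
Let $f:U\to U'$ be a homeomorphism between open subsets of $\R^3$, and let $\xi:U\to(0,\infty)$ be continuous. There is a PL homeomorphism $g$ of $U$ onto $U'$ with $|g-f|<\xi$. There is also a diffeomorphism with this property. If $f$ is a diffeomorphism near a relatively closed set $K$, the latter can be taken equal to $f$ near $K$.
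\end{theorem}

\begin{theorem}[{\cite[Theorem~5.1]{EK}}]\label{ek}
Let $K$ be a compact subset of an open set $O\subseteq\R^3$, and let $\eps>0$. There is $\delta>0$ such that every embedding $O\to\R^3$ which is $\delta$-close to the inclusion agrees near $K$ with a homeomorphism of $\R^3$ supported in $O$ and $\eps$-close to the identity.
\end{theorem}

The PL statement in Theorem~\ref{moise} is~\cite[Theorem~36.1]{Moise}; for the smooth one see also~\cite[Essay~V]{KS}. The smooth statement and Theorem~\ref{ek} serve only to prove Theorem~\ref{bilip} and the next proposition, which reduces our task to finding locally bi-Lipschitz approximations.

\begin{proposition}\label{smooth}
The conclusions of Theorem~\ref{main} hold if $u\in\Hom(\Omega,\Delta)$ is locally bi-Lipschitz.
\end{proposition}

\paragraph{\textbf{Approximation along two graphs}}
We triangulate $\Omega$ and $\Delta$ independently and at random. The $1$-skeleta $\Gamma$ and $\Gamma'$ then satisfy $u(\Gamma)\cap\Gamma'=\emptyset$. So one PL homeomorphism $g$ can approximate both $u$ along $\Gamma$ and $u^{-1}$ along $\Gamma'$. Let $\phi$ and $\phi'$ push most of $\Omega$ towards $\Gamma$ and most of $\Delta$ towards $\Gamma'$. The basic observation is that, for $p,q<2$, both energies of
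\[
v=(\phi')^{-1}\circ g\circ\phi
\]
are controlled by the behaviour of $g$ on the two graphs alone. On average they are at most a constant times those of $u$. This combines the random projections of Federer and Fleming~\cite{FF}, the stretching between dual skeleta of Stallings~\cite{Stallings}, and the shrinking used for manifold-valued Sobolev maps by Bethuel~\cite{Bethuel}.

\paragraph{\textbf{Lebesgue blocks}}
A constant factor can be lost only where $u$ has little energy. As in~\cite{DP}, we want $v$ to be affine around the Lebesgue points where $Du$ is invertible. For our exponents $u$ need not be uniformly close to its tangent map at such a point. However, on most blocks of cells the two graphs cross the two triangulations as they would under the tangent map. An innermost circle argument, as in the theory of normal surfaces, then makes $g$ affine on the block and keeps the control on the graphs.

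\paragraph{\textbf{Vanishing Jacobian}}
In the remaining region $Du$ has rank at most one. We regularize $u$ in a thin tube around a segment, and expand the tube to fill a cylinder. The idea of compressing the kernel of $Du$ in this way appears in~\cite{OA1} for the forward problem.

\subsection*{Plan of the paper}
Section~\ref{sec:not} introduces the random triangulations. The three parts just described occupy Sections~\ref{sec:graph}, \ref{sec:block} and~\ref{sec:deg}, and Theorem~\ref{main} is deduced in the last of these. Section~\ref{sec:smooth} proves Theorem~\ref{bilip} and Proposition~\ref{smooth}.

\section{Preliminary Notation and Definitions}\label{sec:not}

Until Section~\ref{sec:smooth} we assume $1\le p,q<2$. The constants $C,c>0$ depend only on $p$ and $q$, unless otherwise indicated. Matrices carry the operator norm, a dot denotes the derivative along an edge, and objects in the target carry a prime. We set
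\begin{gather*}
\dd(u,v)=\int_\Omega|Du-Dv|^p+\int_\Delta|Du^{-1}-Dv^{-1}|^q\,,\\
\D(u)=\int_{\{J_u=0\}}|Du|^p+\int_{\{J_{u^{-1}}=0\}}|Du^{-1}|^q\,.
\end{gather*}

\begin{definition}[Fine closeness]
We say that $v$ can be chosen \emph{finely close} to $u$ if, for every positive continuous $\xi$ on $\Omega$, it can be chosen with $|v-u|<\xi$.
\end{definition}

In the corresponding topology, composition and inversion of homeomorphisms are continuous. For relatively closed sets $K$ and $K'$, the condition $u(K)\cap K'=\emptyset$ is open. We also use three elementary facts.

\begin{enumerate}
\item[(F1)] A local homeomorphism $v$ with $|v-u|<\frac12\dist(u,\partial\Delta)$ is a homeomorphism onto $\Delta$. Indeed it is properly homotopic to $u$, so it is a covering of degree $\pm1$ on each component.
\item[(F2)] Let $u\in\Hom(\Omega,\Delta)$, let $V\subset\subset\Omega$ be open, and let $v\in\Hom(V,u(V))$. If $v-u$ and $v^{-1}-u^{-1}$ tend to zero at the boundaries, they lie in $W^{1,p}_0$ and $W^{1,q}_0$. Hence $v$, extended by $u$, belongs to $\Hom(\Omega,\Delta)$.
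\item[(F3)] Let $f$ be continuous, and equal to a smooth map on each set of a locally finite closed cover. If Sobolev maps satisfy $\gamma_k\to\gamma$ and $D\gamma_k\to D\gamma$ a.e., then $D(f\circ\gamma_k)\to D(f\circ\gamma)$ a.e. Indeed, at almost every point the chain rule holds with any of the smooth pieces available there.
\end{enumerate}

\begin{definition}[Whitney triangulation]\label{def:whitney}
A \emph{size function} is a positive $10^{-3}$-Lipschitz function $s\le10^{-3}\dist(\cdot,\partial\Omega)$. There is one below every positive continuous function. Given $s$ and $h\in2^{\Z}$, the \emph{mesh} is $m=\min\{s,h\}$. Let $\W$ be the family of maximal closed dyadic cubes $Q\subseteq\Omega$ with side at most $\min_Qm$. The side of $Q$ is comparable to $m$ on the concentric cube $20Q\subseteq\Omega$. Coning first the minimal square faces and then the cubes from their centres gives a triangulation of $\Omega$ with finitely many shapes. Its $1$-skeleton contains all the edges of the cubes.
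\end{definition}

We call \emph{tiles} the tetrahedra of the barycentric subdivision of this triangulation. Each tile is the join of a segment of the $1$-skeleton and a segment of the dual graph, which connects the barycentres of the tetrahedra to those of their faces.

\begin{definition}[Random frame]
In a \emph{standard frame} the $1$-skeleton is called red and the dual graph blue. We let $\rho$ be the affine interpolation of $c_0m$ on the Whitney triangulation. In a \emph{reversed frame} the colours are exchanged, and $\rho$ is affine on the tiles, equal to $c_0m$ at the red vertices and to $0$ at the blue ones. The absolute constant $c_0>0$ is so small that $|D\rho|\le1/2$. In both cases we move the whole structure by the homeomorphism $x\mapsto x+\rho(x)\omega$ of $\Omega$, where $\omega$ is uniformly distributed in the unit ball. We call $\Gamma$ and $\Gamma^*$ the resulting red and blue graphs and, for a standard frame, $\T$ the resulting triangulation. Finally,
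\[
\mu=m^2\,\H^1|_\Gamma\,,\qquad w(x)=\frac{m(x)}{\dist(x,\Gamma)}\,.
\]
\end{definition}

If $h$ is small, then $m=h$ on any given compact set, and a standard frame is there just translated by $c_0h\omega$. In a reversed frame the blue graph does not move. For every Borel function $f\ge0$, every $x\in\Omega$ and every $1\le r<2$, the expectations satisfy
\begin{equation}\label{average}
\EE\int f\,d\mu\le C\int_\Omega f\,,\qquad\EE\,w(x)^r\le C(r)\,.
\end{equation}
The first inequality holds because each point of a red edge is uniformly distributed in a ball of radius comparable to $m$. For the second, cut the red edges near $x$ into $C/\delta$ pieces of length $\delta m(x)$. Each piece comes within $\delta m(x)$ of $x$ with probability at most $C\delta^3$. So $w(x)>1/\delta$ has probability at most $C\delta^2$.

Now take independent frames in $\Omega$ and $\Delta$. The \emph{costs} of a homeomorphism $g$ on sets $Y\subseteq\Gamma$ and $Y'\subseteq\Gamma'$ are
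\[
\E(g,Y)=\int_Yw'(g)^p\,|\dot g|^p\,d\mu\,,\qquad\E'(g,Y')=\int_{Y'}w(g^{-1})^q\,|(g^{-1})^{\displaystyle\cdot}|^q\,d\mu'\,.
\]
The frames are \emph{admissible} for $u\in\Hom(\Omega,\Delta)$ if the following hold: $u$ is of class $W^{1,p}$ on each edge of $\Gamma$, with derivative given by $Du$; the corresponding property holds for $u^{-1}$ on $\Gamma'$; and $u(\Gamma)\cap\Gamma'=\emptyset$. This happens almost surely. The first two properties follow by applying~\eqref{average} to smooth approximations. For the third, $\int w'(u)|\dot u|\,d\mu$ has finite expectation, while it diverges if $u(\Gamma)$ meets $\Gamma'$.

We shall repeatedly use two PL moves.

\emph{Coning.} Let $X$ be a finite polygonal graph in a convex polytope $P$, meeting $\partial P$ only at endpoints $y_1,\dots,y_k$, and let $y_0$ be interior to $P$. There is a PL homeomorphism of $P$, fixing $\partial P$, which carries $X$ into the union of the segments $[y_i,y_0]$ and a set of arbitrarily small length near $y_0$. To see this, first turn the last segment at each $y_i$ towards $y_0$. Then $X$ is radial outside a slightly smaller homothetic copy of $P$. Shrink this copy by a homothety, and extend over the collar preserving the rays through the points $y_i$.

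\emph{Sliding.} A PL homeomorphism of an edge $e$ fixing its endpoints extends, with no larger displacement, to a PL homeomorphism supported in an arbitrarily thin bipyramid with axis $e$. It suffices to take its join with the identity of a small triangle boundary around the midpoint of $e$.

\section{Approximation along two graphs}\label{sec:graph}

The first goal of this section is the following result.

\begin{proposition}\label{graph}
Let two frames be admissible for $u$. There is a PL homeomorphism $g:\Omega\to\Delta$, finely close to $u$, such that $\|g-u\|_{W^{1,p}(e)}$ and $\|g^{-1}-u^{-1}\|_{W^{1,q}(e')}$ are smaller than positive numbers prescribed arbitrarily for all the edges $e\subseteq\Gamma$ and $e'\subseteq\Gamma'$.
\end{proposition}

Inscribed polygons cannot be used, since they may have the wrong knot type. We control lengths through the number of crossings with a system of walls instead. A related count is used in~\cite{OA1}.

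\begin{proof}
We describe the operations for the graph $X=u(\Gamma)$. The symmetric ones are performed for $u^{-1}(\Gamma')$. Since $X\cap\Gamma'=\emptyset$, neither set of operations affects the other graph.

\step{I}{A system of convex cells.}
The set $X$ has locally finite length. We choose all the planes below generically, one after another. Thus each meets $X$ in a locally finite set containing no vertex, and no point of $X$ lies on two of them.

Take Whitney cubes of $\Delta$ from a generically translated dyadic grid. Let $Q_i$ be those meeting $X$; with a small size function they miss $\Gamma'$. Given $\delta_i>0$, we cut $Q_i$ into finitely many convex cells of two kinds. A \emph{simple} cell is a box which meets $X$ in one subarc of an edge; this arc touches the boundary only at its endpoints, which lie on opposite faces. The other cells $P$ satisfy
\begin{equation}\label{cells}
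\sum_P\diam P\cdot\#(X\cap\partial P)<\delta_i\,.
\end{equation}

To do so, note that $\H^1$-almost every $y\in X$ is the image of a Lebesgue point of $\dot u$ where $\dot u\ne0$. Since $u$ is a homeomorphism, the blow-ups of $X$ at $y$ converge to the tangent line, with convergence of the lengths. In a small ball about $y$, therefore, most planes orthogonal to the tangent meet $X$ exactly once. So the ball contains a thin simple box holding all but an arbitrarily small fraction of the length of $X$ in the ball.

By the Vitali--Besicovitch theorem, finitely many disjoint simple boxes cover $X\cap Q_i$ up to an arbitrarily small length $\lambda$. Cut the rest of $Q_i$ by the planes of their faces and by a cubical grid of step $r$. For a suitable position of the grid, the sum in~\eqref{cells} is at most $C\lambda+O(r)$. This proves~\eqref{cells}.

We call \emph{walls} the boundaries of the cells, and \emph{crossings} the points of $X$ on the walls.

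\step{II}{A PL map with no more crossings.}
Let $S\subseteq\Omega$ be the closed discrete set corresponding to the crossings of both graphs. Apply Theorem~\ref{moise} on $\Omega\setminus S$, with $\xi$ small and tending to zero at $S$. We obtain a homeomorphism $g$, equal to $u$ on $S$ and PL elsewhere, with exactly the same crossings as $u$.

Let $y=g(x)$ be a crossing, with $x\in\Gamma$. Take a small cube $Y$ centred at $y$ in which the walls reduce to a flat square $\Sigma$. We may assume that $g^{-1}(Y)$ lies in a ball which $\Gamma$ meets in a diameter. Take a much smaller cube $Q$ centred at $x$, with axis on $\Gamma$, such that $g(Q)$ is interior to $Y$ and $g(\partial Q)$ is transversal to $\Sigma$. Call \emph{poles} the two points of $\Gamma\cap\partial Q$.

Let $\Sigma_0$ be the closure of the component of $\Sigma\setminus g(\partial Q)$ containing $\partial\Sigma$. Its inner boundary circles bound disjoint discs in $\Sigma$, and only one of these discs meets $g(\Gamma)$. The preimages of the other circles therefore do not link the axis. Hence at most one of the preimage circles separates the poles on $\partial Q$.

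Each preimage circle bounds a disc on $\partial Q$ not containing the south pole. Push these discs into $Q$, making them disjoint. Altogether they cross the axis at most once. Now redefine $g$ in $Q$ as a PL homeomorphism onto $g(Q)$, by Alexander's theorem. The images of the pushed discs complete $\Sigma_0$ to a PL disc with boundary $\partial\Sigma$, which $g(\Gamma)$ crosses at most once. Compose $g$ with a PL homeomorphism supported in $Y$ which takes this disc onto $\Sigma$.

After doing this at all the points of $S$, the map $g$ is PL. Each crossing has been replaced by at most one crossing, as near as we wish.

\step{III}{Length.}
Apply the coning move in every cell. In a simple cell, take for $y_0$ the midpoint of the two crossings. By~\eqref{cells}, the new map satisfies
\[
\H^1(g(e))\le\H^1(u(e))+2\sum_{i:\ Q_i\cap u(e)\ne\emptyset}\delta_i
\]
for every edge $e$. It is finely close to $u$, because the cells are small. The excess of length can be prescribed edge by edge.

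\step{IV}{Parametrization.}
By the sliding move, it remains to prove the following. Let $\gamma\in W^{1,p}(e)$ be injective, and let injective PL paths $\gamma_k$ converge uniformly to $\gamma$, with $\limsup\H^1(\gamma_k(e))\le\H^1(\gamma(e))$. Then $\gamma_k\circ\chi_k\to\gamma$ in $W^{1,p}$ for some PL homeomorphisms $\chi_k$ of $e$ converging uniformly to the identity.

Write $\gamma_k=c_k\circ\lambda_k$ and $\gamma=c\circ\lambda$, where $c_k$ and $c$ have constant speed on $[0,1]$. Lower semicontinuity of length on subarcs gives $\lambda_k\to\lambda$, hence $c_k\to c$, uniformly. The speeds converge too, so $\dot c_k\to\dot c$ in $L^2$. As $\dot\lambda=0$ a.e.\ on the preimage of a null set, dominated convergence gives $c_k\circ\lambda\to\gamma$ in $W^{1,p}$. By (F3) we may replace $\lambda$ by a sufficiently fine PL interpolation $\tilde\lambda_k$. Then $\chi_k=\lambda_k^{-1}\circ\tilde\lambda_k$ is as required.
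\end{proof}

We now pass from the graphs to the volume. Every point of a tile has the form
\[
x=(1-t)a+tb\,,\qquad0\le t\le1\,,
\]
with $a$ on the red edge and $b$ on the blue edge. This defines continuous maps $t$ on $\Omega$, $a$ on $\Omega\setminus\Gamma^*$ and $b$ on $\Omega\setminus\Gamma$. Since the tiles have bounded shape,
\begin{equation}\label{join}
|Dt|\le\frac Cm\,,\qquad|Da|\le\frac C{1-t}\,,\qquad|Db|\le\frac Ct\le Cw\,,
\end{equation}
and on each tile the volume element is comparable to $m\,t(1-t)\,dt\,da\,db$.

\begin{definition}[Pinching]
Assign a \emph{parameter} in $(0,1/2]$ to every vertex of the tiles. Interpolating along the edges, we get a function $\alpha$ on $\Gamma$ and a function $\beta$ on $\Gamma^*$. The associated \emph{pinching} is
\[
\phi(x)=(1-\hat t\,)a+\hat t\,b\,,\qquad
\hat t=\begin{cases}\dfrac{\alpha(a)\,t}{1-\beta(b)}&\text{if }t\le1-\beta(b)\,,\\[10pt]1-\dfrac{(1-\alpha(a))(1-t)}{\beta(b)}&\text{if }t\ge1-\beta(b)\,.\end{cases}
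\]
\end{definition}

A pinching maps every tile homeomorphically onto itself. It is the identity on a tile whose four parameters equal $1/2$. Its inverse is given by the same formula with the colours exchanged.

\begin{lemma}\label{pinch}
Pinchings are locally bi-Lipschitz and satisfy, independently of the parameters,
\begin{equation}\label{univ}
|D\phi|\le\frac C{1-t}\,,\qquad|D\phi^{-1}|\le Cw\,.
\end{equation}
Let $g:\Omega\to\Delta$ be a PL homeomorphism with $g(\Gamma)\cap\Gamma'=\emptyset$, let $\tau$ be a tile with red edge $e$, and let $v=(\phi')^{-1}\circ g\circ\phi$.
\begin{enumerate}
\item[(i)] If the four parameters of $\tau$ are small enough, then $\int_\tau|Dv|^p\le C\,\E(g,e)$ for every pinching $\phi'$ of $\Delta$.
\item[(ii)] If the parameters of $\tau$ and of the tiles meeting $g(e)$ tend to zero, then $Dv\to D(b'\circ g\circ a)$ in $L^p(\tau)$.
\end{enumerate}
The symmetric statements hold for $v^{-1}$, with $q$ and $\E'$.
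\end{lemma}

\begin{proof}
Let $\delta$ be the largest parameter of $\tau$. We have
\[
D\phi=(1-\hat t\,)Da+\hat t\,Db+(b-a)\otimes D\hat t\,,
\]
and the slopes of $\alpha$ and $\beta$ on the edges of $\tau$ are at most $C\delta/m$.

On $\tau_1=\tau\cap\{t<1-\beta\}$ we have $\hat t\le2\delta t$ and $|D\hat t|\le C\delta/(m(1-t))$. Thus
\begin{equation}\label{outer}
|\phi-a|\le C\delta m\,,\qquad|D\phi-Da|\le\frac{C\delta}{1-t}\qquad\text{on }\tau_1\,.
\end{equation}
On $\tau_2=\tau\setminus\tau_1$ we have $t\ge1/2$, $1-t\le\beta$, $1-\hat t\le(1-t)/\beta$ and $|D\hat t|\le C/(m\beta)$. Thus
\begin{equation}\label{inner}
|D\phi|\le\frac C\beta\,,\qquad J_\phi=\frac{\hat t}t\,\frac{(1-\alpha)^2}{\beta^2}\ge\frac{\hat t}{4\beta^2}\qquad\text{on }\tau_2\,.
\end{equation}
These bounds, and the same ones for $\phi^{-1}$, prove the first assertion. In particular
\begin{equation}\label{chain}
|Dv|\le C\,w'(g\circ\phi)\,|D(g\circ\phi)|\,.
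\end{equation}

By~\eqref{inner}, \eqref{chain} and a change of variables,
\[
\int_{\tau_2}|Dv|^p\le C(g,\tau)\,\delta^{2-p}\int_\tau\frac{w'(g)^p}t\,.
\]
The last integral is finite. Indeed $1/t$ is integrable and bounded away from $e$, the function $w'\circ g$ is bounded near $e$, and $w'\in L^p_{\rm loc}$ because $p<2$. So the contribution of $\tau_2$ tends to zero with $\delta$, uniformly in $\phi'$.

For small $\delta$, the right side of~\eqref{chain} is bounded on $\tau_1$ by $C(g,\tau)/(1-t)$, which lies in $L^p(\tau)$. By~\eqref{outer} and (F3), it converges a.e.\ to $Cw'(g\circ a)|D(g\circ a)|$. By~\eqref{join},
\[
\int_\tau w'(g\circ a)^p|D(g\circ a)|^p\le C\,\E(g,e)\int_0^1t(1-t)^{1-p}\,dt\le C\,\E(g,e)\,.
\]
Since $\E(g,e)>0$, this proves (i).

For (ii), the analogue of~\eqref{outer} shows that $(\phi')^{-1}-b'$ tends to zero in $W^{1,\infty}$ near $g(e)$. The map $b'\circ g$ is piecewise smooth near $e$. So (F3) and dominated convergence apply again.
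\end{proof}

\section{Approximation on the ``Lebesgue blocks''}\label{sec:block}

This section shows that the only possible loss comes from the sets where the Jacobians vanish.

\begin{proposition}\label{regular}
For every $u\in\Hom(\Omega,\Delta)$ and $\eps>0$ there is a locally bi-Lipschitz $v\in\Hom(\Omega,\Delta)$, finely close to $u$, with $\dd(u,v)\le C\big(\D(u)+\eps\big)$.
\end{proposition}

We use standard frames with the same $h$ in $\Omega$ and $\Delta$. Edges and faces are those of $\T$ and $\T'$. Given $N\ge1$, put $\Lambda=10^3N^2$ and let $R>100\Lambda$.

A \emph{block} is a closed cube $B$ of side $Rh$, together with an $N$ bi-Lipschitz affine map $A=A_B$. We require both meshes to equal $h$ within distance $\Lambda h$ of $B$ and of $A(B)$, respectively. We set
\[
B_j=\{x\in B:\ \dist(x,\partial B)\ge j\Lambda h\}\,.
\]
Each layer $B_j\setminus B_{j+1}$ is much thicker than the simplices of $\T$ and of $A^{-1}(\T')$.

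\begin{definition}[Clean block]
Let $0<\kappa,\eta<1$. A block is \emph{clean} for a homeomorphism $g$ if the following conditions hold.
\begin{enumerate}
\item[(C1)] $\dist(A\sigma,\sigma')\ge\kappa h$ for all $\sigma\in\T$ and $\sigma'\in\T'$ with $\dim\sigma+\dim\sigma'\le2$ such that $\sigma\subseteq B$ or $\sigma'\subseteq A(B)$.
\item[(C2)] $\sup_e|g-A|+\int_e|\dot g-\dot A|<\eta h$ for every edge $e\subseteq B$. The same holds for $g^{-1}$ and $A^{-1}$ on every edge $e'\subseteq A(B)$.
\item[(C3)] $g(e)\cap A(B_1)=\emptyset$ for every edge $e\not\subseteq B$, and $g^{-1}(e')\cap B_1=\emptyset$ for every edge $e'\not\subseteq A(B)$.
\end{enumerate}
\end{definition}

For clean blocks with disjoint interiors, the sets $A_B(B_2)$ are disjoint. Indeed, suppose that $y\in A_B(B_2)\cap A_{\tilde B}(\tilde B_2)$. By (C2), some edge in $\tilde B_1$ has an image passing within $3Nh$ of $y$. This contradicts (C3) for $B$.

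\begin{lemma}\label{linear}
Given $N$ and $\kappa$, there is $\eta>0$ with the following property. Let $g:\Omega\to\Delta$ be a PL homeomorphism with $g(\Gamma)\cap\Gamma'=\emptyset$. Let $\C$ be a finite family of blocks with disjoint interiors, clean for $g$. Let $U_i\subset\subset\Omega$ be disjoint open cubes such that each $B\in\C$ satisfies $B\subseteq U_i$ and $A_B(B)\subseteq g(U_i)$ for some $i$. Then there is a PL homeomorphism $\tilde g:\Omega\to\Delta$, equal to $g$ outside $\bigcup U_i$ and with $\tilde g(\Gamma)\cap\Gamma'=\emptyset$, such that:
\begin{enumerate}
\item[(i)] $\tilde g=A_B$ on $B_8$ for every $B\in\C$;
\item[(ii)] $\E(\tilde g,e)\le C(N)\,\E(A_B,e)$ for the edges $e\subseteq B_2$, $B\in\C$, and $\tilde g=g$ on all the other edges;
\item[(iii)] $\E'(\tilde g,e')\le C(N)\,\E'(A_B,e')$ for the edges $e'\subseteq A_B(B_2)$, $B\in\C$, and $\tilde g^{-1}=g^{-1}$ on all the other edges.
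\end{enumerate}
\end{lemma}

We postpone the proof of the lemma and first deduce the proposition from it.

\begin{proof}[Proof of Proposition~\ref{regular}]
Fix small size functions in $\Omega$ and $\Delta$. Let $U_i$ be the interiors of the Whitney cubes of $\Omega$ for $h=1$. Our map will be $v=(\phi')^{-1}\circ\tilde g\circ\phi$, with $g$ given by Proposition~\ref{graph} and $\tilde g$ by Lemma~\ref{linear}. The maps $\phi$, $\phi'$ and $g^{-1}\circ\tilde g$ move points by at most a constant times the size functions. So $v$ will be finely close to $u$, whatever the other choices. These are made in the order $N,R,\kappa,\eta,h$.

\step{I}{The Lebesgue blocks.}
Up to a null set, $\{J_u\ne0\}$ is a countable union of compact sets on each of which $u$ agrees with a $C^1$ diffeomorphism. The same holds for $u^{-1}$. Hence $u$ maps a full subset of $\{J_u\ne0\}$ onto a full subset of $\{J_{u^{-1}}\ne0\}$, preserving null sets in both directions, and there $Du^{-1}\circ u=(Du)^{-1}$.

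By the theorems of Lusin, Lebesgue and Egorov, we find $N$ and a compact set $G\subseteq\bigcup U_i$ with the following properties. First,
\begin{equation}\label{tail}
\int_{\Omega\setminus G}|Du|^p+\int_{\Delta\setminus u(G)}|Du^{-1}|^q\le\D(u)+\eps\,.
\end{equation}
Second, $u$ and $Du$ agree on $G$ with a $C^1$ map and its differential, and the tangent maps $A_x$, $x\in G$, are $N$ bi-Lipschitz. Third, as $r\to0$,
\begin{gather}
\int_{\{|z-x|<r\}}\Big(|Du-DA_x|+\frac{|u-A_x|}r\Big)\,dz=o(r^3)\,,\label{leb1}\\
\int_{u(E)}|Du^{-1}|\le N^4|E|+o(r^3)\qquad\text{for Borel sets }E\subseteq\{|z-x|<r\}\,,\label{leb2}
\end{gather}
uniformly in $x\in G$ and in $E$. Fourth, the symmetric properties hold for $u^{-1}$ on $u(G)$. Here~\eqref{leb2} is the differentiation theorem for the measure $E\mapsto\int_{u(E)}|Du^{-1}|$, whose density is at most $N^4$ on $G$.

Let $\G$ be the family of the cubes of the grid of side $Rh$ which meet $G$. For $B\in\G$ choose $x\in B\cap G$ and set $A_B=A_x$. These choices do not depend on $\omega$ and $\omega'$. For small $h$, each $B\in\G$ is a block, and $B\subseteq U_i$, $A_B(B)\subseteq u(U_i)$ for some $i$. Moreover
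\begin{equation}\label{onG}
|u-A_B|\le h\qquad\text{on }B\cap G\,.
\end{equation}

\step{II}{Most blocks are clean.}
Fix $B\in\G$. Condition (C1) concerns at most $C(N,R)$ nearby pairs. For each of them, the bad translations of $\sigma'$ lie in a slab of width $2\kappa h$. We fix $\kappa$ so that (C1) fails with probability at most $1/R$, and take $\eta$ from Lemma~\ref{linear}. By~\eqref{leb1} and~\eqref{average}, the probability that (C2) fails for $u$ tends to zero with $h$.

Suppose now that an edge $e\not\subseteq B$ has an image meeting $A(B_1)$. Start from an endpoint of $e$ outside $B$, and follow edges along which a linear function separating it from $B$ increases. This path stays outside $B$ and leaves every compact subset of $\Omega$. So its image leaves $A(B_{1/2})$. The edge $e$ and the path avoid $B_{1/4}$, and therefore
\[
\int_{\Gamma\cap E}|Du|\,d\H^1\ge h\,,\qquad\text{where }E=u^{-1}\big(A(B_{1/2})\big)\setminus B_{1/4}\,.
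\]
On $u(E)$ we have $|u^{-1}-A^{-1}|\ge h$. The versions of~\eqref{leb1} and~\eqref{leb2} for the inverse give first $|u(E)|=o(h^3)$ and then $\int_E|Du|=o(h^3)$. Since $m=h$ on $E$, by~\eqref{average} our event has probability $o(1)$. The other half of (C3) is symmetric.

For small $h$, then, each block is clean for $u$ with probability at least $1-2/R$. Let $\C\subseteq\G$ be the family of the clean blocks, and let
\[
S=\bigcup_{B\in\G}B\setminus\bigcup_{B\in\C}B_{11}\,.
\]
Writing $C_N$ for constants which also depend on $N$ and $|\Omega|$, we have $\EE|S|\le C_N/R$. The set $S$ is a union of blocks and thick shells. With~\eqref{onG} this gives
\begin{equation}\label{muS}
\mu(S)+\mu'\big(u(G\cap S)\big)+|u(G\cap S)|\le C_N|S|\,,\qquad u(G\setminus S)\subseteq\bigcup_{B\in\C}A_B(B_{10})\,.
\end{equation}

\step{III}{Choice of the frames.}
Let $\phi_k$ be the pinching with parameter $1/2$ at the vertices in $\bigcup_{B\in\G}B_9$, and $1/k$ at the others. It does not depend on $\omega'$. Consider
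\begin{align*}
X_1&=\int_{\Omega\setminus G}w'(u)^p|Du|^p\,d\mu\,,&X_2&=\int_{G\cap S}w'(u)^p\,d\mu\,,\\
X_3&=\sum_{B\in\G}\int_{B\setminus B_{10}}w'(A_B)^p\,d\mu\,,&X_4&=\liminf_{k\to\infty}\sum_{B\in\G}\int_{B_8\setminus B_{10}}w'(A_B\circ\phi_k)^p|D\phi_k|^p\,dx\,.
\end{align*}
Integrate first in $\omega'$ and use~\eqref{average}. For $X_4$, use also Fatou's lemma and~\eqref{univ}. We obtain
\[
\EE X_1\le C\int_{\Omega\setminus G}|Du|^p\,,\qquad\EE X_3+\EE X_4\le\frac{C_N}R\,.
\]
The set $S$ is random, so for $X_2$ we fix $r\in(p,2)$ and use H\"older's inequality:
\[
\EE X_2\le\Big(\EE\int_Gw'(u)^r\,d\mu\Big)^{p/r}\big(\EE\,\mu(S)\big)^{1-p/r}\le C_NR^{p/r-1}\,.
\]
Define $X_1',\dots,X_4'$ symmetrically, using the sets $u(G)$, $u(G\cap S)$ and $A_B(B_j)$. In the term of $X_4'$ belonging to $B$, use the pinching with parameter $1/2$ on $A_B(B_9)$ and $1/k$ elsewhere. The corresponding estimates hold. We fix admissible frames for which these eight variables and $|S|$ are all at most ten times their expectations.

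\step{IV}{Conclusion.}
Take $g$ from Proposition~\ref{graph}, so close to $u$ that the hypotheses of Lemma~\ref{linear} hold for $\C$, and that the cost of every edge is at most twice its cost for $u$. Let $\tilde g$ be given by the lemma.

Define $\phi$ by the parameter $1/2$ at the vertices in $\bigcup_{B\in\C}B_9$, which we call \emph{free}. At the other vertices in the clean blocks use $1/k$, with $k$ large along a subsequence realizing $X_4$. At all the remaining vertices use small parameters. By local finiteness we can arrange that Lemma~\ref{pinch}(i) applies to $\tilde g$ on every tile without free vertices. Define $\phi'$ in the same way. The two choices do not constrain each other, because that estimate holds for every pinching on the other side.

The map $v=(\phi')^{-1}\circ\tilde g\circ\phi$ equals $A_B$ on $B_{10}$ for $B\in\C$. Let $I$ be the union of these cubes. The edges relevant to tiles without free vertices do not meet $I$. So these tiles contribute at most $CX_1+C_N(X_2+X_3)$ to $\int|Dv|^p$, by Lemma~\ref{linear}(ii). A tile with a free vertex lies in some $B_8$, and on it $\tilde g=A_B$ and $\phi=\phi_k$. There we use~\eqref{chain}. Altogether,
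\[
\int_{\Omega\setminus I}|Dv|^p\le CX_1+C_N(X_2+X_3+X_4)+\eps\,.
\]
We also have
\[
\int_{\Omega\setminus I}|Du|^p\le\int_{\Omega\setminus G}|Du|^p+N^p|S|\,.
\]
As $h\to0$, we have $Dv-Du\to0$ uniformly on $I\cap G$, because $Du$ is continuous on $G$. Moreover $|I\setminus G|\to0$, because $G$ is compact, and $|Dv|\le N$ on $I$. Taking $R$ large and then $h$ small, we conclude from~\eqref{tail} that
\[
\int_\Omega|Dv-Du|^p\le C\big(\D(u)+\eps\big)\,.
\]
By~\eqref{muS}, the same argument applies to $v^{-1}$, with the disjoint sets $A_B(B_{10})$ in place of the cubes $B_{10}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{linear}]
We modify $g$ several times, keeping its name.

\step{I}{The intersections of dimension zero.}
Fix $B\in\C$. By (C1), if $\sigma\subseteq B$ or $\sigma'\subseteq A(B)$, then $A\sigma$ and $\sigma'$ either meet transversally or are at least $\kappa h$ apart.

Let $Ae$ meet a face $F'$ at a point $y\in A(B_4)$. The angle between them is at least $c(\kappa,N)$. The other faces, and the images under $A$ of the other edges, are at distance at least $c(\kappa,N)h$ from $y$. By (C2), the height of $g$ over the plane of $F'$ is monotone along $e$ up to a variation smaller than $\eta h$. So some regular value of modulus at most $\eta h$ is taken exactly once. Compose $g$ with a PL homeomorphism which, near $y$, translates this level onto the plane of $F'$. We take it supported in a ball of radius $c(\kappa,N)h$ about $y$, with differential within $C(\kappa,N)\eta$ of the identity. For small $\eta$, the arc $g(e)$ now crosses $F'$ exactly once.

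Do the same for $g^{-1}$ at the corresponding points in $B_4$. Then make an arbitrarily small perturbation, supported in $A(B_3)$, which puts $g(\T)$ in general position with the simplices of $\T'$ in $A(B_4)$. The blocks remain clean, with $C(\kappa,N)\eta$ in place of $\eta$. Together with (C3) this gives
\begin{equation}\label{count}
\#\big(g(\sigma)\cap\sigma'\big)=\#\big(A\sigma\cap\sigma'\big)\in\{0,1\}
\end{equation}
whenever $\dim\sigma+\dim\sigma'\le3$ and either $\sigma\subseteq B_5$ or $\sigma'\subseteq A(B_5)$.

\step{II}{Removal of the circles.}
Call a face \emph{marked} if it lies in $B_5$ or in $A_B(B_5)$, respectively, for some $B\in\C$. Suppose that $AF\cap F'$ is a segment and that one of the two faces is marked for the block in question. By~\eqref{count}, the $1$-manifold $g(F)\cap F'$ has exactly two boundary points. So it consists of one \emph{principal arc} and possibly some circles.

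On a marked face $F'$, the principal arcs and $\partial F'$ form a graph containing all the points of $g(\Gamma)\cap F'$. This graph is connected, being isomorphic to the $1$-skeleton of the decomposition of $F'$ into convex polygons by $A(\T)$. A circle of intersection is disjoint from this graph. It therefore bounds a disc in $F'$ which misses $g(\Gamma)$ and the principal arcs. The symmetric statement holds on marked faces $F$.

Consider the circles in $g(F)\cap F'$ for all pairs of marked faces, including pairs from different blocks. If there are any, choose one which is innermost on its face $F'$. It bounds discs $\Sigma'\subseteq F'$ and $\Sigma\subseteq g(F)$. Their union is a PL sphere disjoint from $g(\Gamma)\cup\Gamma'$ and from the principal arcs. This sphere lies in a single set $g(U_i)$, and it bounds a PL ball $W$ there, because $U_i$ is convex.

No component of $\Gamma$ or $\Gamma'$ is compact, so $W$ misses $g(\Gamma)\cup\Gamma'$. By connectedness, $W$ also misses the principal arcs, and it meets the images of the marked faces of $\T$ only in $\Sigma$. Push $\Sigma$ across $W$ and slightly beyond $\Sigma'$, by a PL homeomorphism supported near $W$. This removes at least one of our circles and creates none. It fixes both graphs and the principal arcs. After finitely many such moves, no circle is left between marked faces.

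\step{III}{The two overlays are isomorphic.}
Fix $B\in\C$. We claim that there is a PL embedding $H$ of the union of the convex cells $A\sigma\cap\sigma'$, with $\sigma\subseteq B_5$ and $\sigma'\subseteq A(B_5)$, such that
\[
H(A\sigma\cap\sigma')=g(\sigma)\cap\sigma'
\]
for all these pairs. We argue by induction on $d=\dim\sigma+\dim\sigma'-3$. For $d\le0$ this is~\eqref{count}.

For $d\ge1$, general position makes $g(\sigma)\cap\sigma'$ a compact $d$-manifold with boundary
\[
\big(g(\partial\sigma)\cap\sigma'\big)\cup\big(g(\sigma)\cap\partial\sigma'\big)\,.
\]
By induction, this boundary is the image under $H$ of the boundary of $A\sigma\cap\sigma'$. So it is a PL $(d-1)$-sphere or is empty. The manifold has no closed component. For two faces this is Step~II, and in all the other cases the manifold lies in a $d$-dimensional ball. It is therefore empty when $A\sigma\cap\sigma'$ is empty. Otherwise it is a PL ball: this is clear for $d=1$, and it is the theorem of Schoenflies or Alexander for $d=2,3$. We extend $H$ by coning. Distinct cells have disjoint relative interiors, so $H$ is injective, and the claim follows.

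Let $K$ and $K'$ be the unions of the simplices contained in $B_6$ and in $A(B_6)$. The map $H$ sends each simplex of $K'$ into itself, and likewise all its faces. So it sends each such simplex onto itself. The same holds for $g^{-1}\circ H\circ A$ on $K$. Thus
\[
\Psi=H^{-1}\ \text{ on }K'\,,\qquad\psi=g^{-1}\circ H\circ A\ \text{ on }K
\]
are PL homeomorphisms preserving every simplex, and $\Psi\circ g\circ\psi=A$ on $B_7$.

\step{IV}{Extension and costs.}
Extend $\Psi$ by the identity to the vertices and edges not in $K'$, and to all the simplices disjoint from $K'$. On each remaining face, extend its boundary values within a thin collar, so that the points of $g(\Gamma)$ are fixed. On each remaining tetrahedron take any PL extension, followed by the coning move for the image of $g(\Gamma)$, with $y_0$ the barycentre. Extend $\psi^{-1}$ in the same way, using $g^{-1}(\Gamma')$. Different blocks give disjoint supports. We do this for all of them and set $\tilde g=\Psi\circ g\circ\psi$.

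Since $\psi$ preserves each edge $e$, we have $\tilde g(e)=\Psi(g(e))$. We claim that
\begin{equation}\label{wlength}
\int_{\tilde g(e)}w'\,d\H^1\le C(N)\int_{Ae}w'\,d\H^1\qquad\text{for }e\subseteq B_2\,.
\end{equation}
The part of $\tilde g(e)$ in $K'$ lies on $Ae$. The part which was not moved is controlled by (C1) and (C2), if $\eta$ is small in terms of $\kappa$ and $N$. Apart from sets of arbitrarily small length near the barycentres, the rest consists of at most $C(N)$ segments.

Each of these joins a point $y$ on the boundary of a tetrahedron to its barycentre, and $\dist(y,Ae)\le\kappa h/2$. Let $d=\dist(y,\Gamma')$, so that $d\ge\kappa h/2$. The point of the segment at distance $r$ from $y$ is at distance at least $\max\{cr,d-r\}\ge c(d+r)$ from $\Gamma'$. The integral of $w'$ on the segment is thus at most $C\int_0^hh\,(d+r)^{-1}dr$. On the other hand, $Ae$ has length at least $c(N)h$ and passes within $2d$ of $\Gamma'$. So the integral of $w'$ on $Ae$ is at least $c(N)$ times the same quantity. This proves~\eqref{wlength}.

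Finally, apply the sliding move to every edge $e\subseteq B_2$ not contained in $B_7$, making $w'(\tilde g)|\dot{\tilde g}|$ constant on $e$ up to a factor $2$. The supports can be taken in $B\setminus B_8$ and disjoint from $\tilde g^{-1}(\Gamma')$. By~\eqref{wlength} and H\"older's inequality,
\[
\E(\tilde g,e)\le Ch^{3-p}\Big(\int_{\tilde g(e)}w'\,d\H^1\Big)^p\le C(N)\,\E(A,e)\,.
\]
For $e\subseteq B_7$ the estimate is trivial. Thus (i) and (ii) hold, and the symmetric operations give (iii). All the modifications were supported in the sets $U_i$ or $g(U_i)$, and kept the two graphs disjoint.
\end{proof}

\section{Approximation where the Jacobian vanishes}\label{sec:deg}

It remains to remove the term $\D(u)$.

\begin{proposition}\label{degenerate}
For every $u\in\Hom(\Omega,\Delta)$ and $\eps>0$ there is $\tilde u\in\Hom(\Omega,\Delta)$, finely close to $u$, with $\dd(u,\tilde u)+\D(\tilde u)\le\eps$.
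\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Proposition~\ref{degenerate}, then Proposition~\ref{regular}, and then Proposition~\ref{smooth}. At each stage the new map is finely close to the previous one, and their distance $\dd$ is arbitrarily small. The uniform estimate for the inverses follows from fine closeness.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{degenerate}]
We first treat the set $\{J_u=0\}$.

\step{I}{The degenerate points.}
Up to a null set, $\{J_u=0\}$ is a countable union of compact sets $E$ on which $u$ is Lipschitz. For each of them $|u(E)|=0$. The measure $Y\mapsto\int_{u(Y)}|Du^{-1}|^q$ vanishes on $E$, so it has density zero at almost every point of $E$.

Moreover $Du$ has rank at most one a.e.\ on $E$. This is known~\cite{HMPS}, and the proof is short. Almost every line $l$ parallel to a coordinate axis meets $u(E)$ in a null set, and $u^{-1}$ is locally absolutely continuous on $l\cap\Delta$. Hence $\H^1(E\cap u^{-1}(l))=0$. The coarea formula, applied to the pairs of components of $u$, shows that all $2\times2$ minors of $Du$ vanish a.e.\ on $E$.

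Fix a Lebesgue point of $Du$ in $L^p$ at which the rank is one and the density above is zero. After similarities in the domain and the target, we may assume that this point is the origin and that $Du(0)=P$, where $Px=x_1\ee_1$. Write $x=(x_1,z)$, and let $Z=\{|x_1|\le1,\ |z|\le1\}$. We claim that for every $\theta>0$ and all small $r$ there is $\tilde u\in\Hom(\Omega,\Delta)$, equal to $u$ outside $rZ$, with
\begin{equation}\label{local}
\int_{rZ}|D\tilde u-Du|^p+\int_{rZ\cap\{J_{\tilde u}=0\}}|D\tilde u|^p+\int_{u(rZ)}\big(|D\tilde u^{-1}|^q+|Du^{-1}|^q\big)\le\theta r^3\,.
\end{equation}

Fix a small $\eta>0$ and a dyadic number $\sigma\le\eta^3$. Replace $u$ by $u(r\,\cdot)/r$, and write $o(1)$ for quantities tending to zero with $r$ when $\eta$ and $\sigma$ are fixed. Then
\begin{equation}\label{small}
\int_Z|Du-P|^p+\int_{u(Z)}|Du^{-1}|^q=o(1)\,.
\end{equation}

\step{II}{Regularization in a tube.}
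In $V=\{|x_1|<1-\sigma,\ |z|<\sigma\}$ take a standard frame with $s=10^{-3}\dist(\cdot,\partial V)$ and $h=2^{-12}\sigma$. Its red graph contains a segment $\ell=\{|x_1|\le1-3\sigma,\ z=z_0\}$ with $|z_0|\le\sigma/100$, near which $m=h$. By~\eqref{average} and~\eqref{small} we can fix $\omega$ so that $u$ has the Sobolev regularity required for admissibility and
\begin{equation}\label{small2}
\int|Du-P|^p\,d\mu+\int_{u(V)}w(u^{-1})^q|Du^{-1}|^q=o(1)\,.
\end{equation}

On $\ell$ we have $u=x_1\ee_1+f(x_1)$ with $\|\dot f\|_{L^p}=o(1)$. The usual truncation by the maximal function gives $f_0:\R\to\R^3$, with Lipschitz constant $o(1)$, equal to $f$ outside a set of length $o(1)$. The map $\Xi(y)=y+f_0(y_1)$ is a bi-Lipschitz homeomorphism of $\R^3$ whose differential is within $o(1)$ of the identity. We replace $u$ by $\Xi^{-1}\circ u$, and compose with $\Xi$ again at the end. This changes all our estimates only by $o(1)$. Thus we may assume that $u(x)=x_1\ee_1$ on $\ell\setminus Y_0$, where $\H^1(Y_0)=o(1)$.

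In $u(V)$ take a \emph{reversed} frame. Its blue graph contains $\R\ee_1\cap u(V)$, because a dyadic cube can meet this line only along an edge. Hence the map $F=b'\circ u$, defined on $\Gamma$, equals $u$ on $\ell\setminus Y_0$. Moreover $|\dot F|\le Cw'(u)|Du|$ by~\eqref{join}. For every Borel set $Y\subseteq\Gamma$, the expectations in $\omega'$ therefore satisfy
\[
\EE\int_Y|\dot F|^p\,d\mu\le C\mu(Y)+o(1)\,,\qquad\EE\,\E'(u,\Gamma')=o(1)\,.
\]

Let $V_0=\{|x_1|<1-4\sigma,\ |z-z_0|<\eta\sigma\}$. On $V_0$ we have $t\le C\eta$, so $|Da|\le C$ and $|a(x)-x|\le C\eta\sigma$. Since $\ell$ has at most $C/\sigma$ vertices, the set $Y_1=a(V_0)\setminus\ell$ has length at most $C\eta$. We apply the first estimate above to $\Gamma$, to $\Gamma\cap\{|x_1|>1-5\sigma\}$, to $Y_0$ and to $Y_1$. This yields admissible frames with $\E'(u,\Gamma')=o(1)$ and, for small $r$,
\begin{gather*}
\int|\dot F|^p\,d\mu\le C\sigma^2\,,\qquad\int_{\{|x_1|>1-5\sigma\}}|\dot F|^p\,d\mu\le C\sigma^3\,,\\
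\int_\ell|\dot F-\ee_1|^p\,d\H^1+\int_{Y_1}|\dot F|^p\,d\H^1\le C\eta\,.
\end{gather*}

Use Proposition~\ref{graph}, (F3) and Lemma~\ref{pinch}, with summable errors over the tiles. We obtain a locally bi-Lipschitz homeomorphism $v:V\to u(V)$ such that $Dv$ is arbitrarily close to $D(F\circ a)$ in $L^p(V)$, and
\begin{equation}\label{tube1}
\int_V|Dv|^p\le C\sigma^2\,,\qquad\int_{V\cap\{|x_1|>1-4\sigma\}}|Dv|^p\le C\sigma^3\,,\qquad\int_{u(V)}|Dv^{-1}|^q=o(1)\,.
\end{equation}
The meshes vanish at the boundaries, so by (F2) we can extend $v$ by $u$.

Since $t\le C\eta$ on $V_0$, the image under $a$ of Lebesgue measure on $V_0$ is at most $C(\eta\sigma)^2\H^1$. In a tile whose red edge lies on $\ell$ we have $\partial_1a=\ee_1/(1-t)$. It follows that
\begin{equation}\label{tube2}
\int_{V_0}|\partial_1v-\ee_1|^p\le C\eta\,(\eta\sigma)^2\,,\qquad\int_{V_0}|Dv|^p\le C(\eta\sigma)^2\,.
\end{equation}

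\step{III}{Expansion of the tube.}
Define a homeomorphism $\zeta$ of the unit disc as follows. It maps $\{|z|\le1-2\sigma\}$ onto $\{|z-z_0|\le\eta\sigma\}$ by a homothety and a translation. It maps $\{|z|=1-\sigma\}$ radially onto $\{|z|=\sigma\}$, and it fixes the unit circle. On the two annuli in between it is affine along the radii. On the inner annulus we have $|D\zeta|\le C$ and $J_\zeta\ge c\eta\sigma$.

Put $\psi(x_1,z)=(x_1,\zeta(z))$ for $|x_1|\le1-\sigma$, and interpolate linearly to the identity at $|x_1|=1$. Then $\psi$ is a homeomorphism of $Z$ fixing $\partial Z$, bi-Lipschitz with a constant depending only on $\eta$ and $\sigma$. Let $\tilde u=v\circ\psi$. By~\eqref{small} and~\eqref{tube1},
\[
\int_{u(Z)}|D\tilde u^{-1}|^q=o(1)\,.
\]

We estimate $\int|D\tilde u-P|^p$ on three sets. On $\psi^{-1}(V_0)$, the map $\psi$ contracts the variable $z$ by a factor comparable to $\eta\sigma$. So~\eqref{tube2} bounds the integral by $C\eta$.

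The rest of $\psi^{-1}(V)$ has measure at most $C\sigma$, and $|D\psi|\le C$ there. So~\eqref{tube1} bounds the integral by
\[
C\sigma+\frac{C\sigma^2}{\eta\sigma}+\frac{C\sigma^3}{(\eta\sigma)^2}\le C\eta\,.
\]

Outside $\psi^{-1}(V)$ we have $D\tilde u-P=(Du\circ\psi-P)D\psi$, because $\psi$ preserves $x_1$. So the integral there is $o(1)$.

Finally, $\tilde u$ is locally bi-Lipschitz on $\psi^{-1}(V)$, and hence $|Z\cap\{J_{\tilde u}=0\}|\le C\sigma$. Choosing $\eta$ and then $r$ small, we get~\eqref{local}.

\step{IV}{Conclusion.}
By Vitali's theorem, finitely many disjoint cylinders satisfying~\eqref{local} cover $\{J_u=0,\ Du\ne0\}$, up to a set on which $\int|Du|^p$ is arbitrarily small. Modify $u$ in all of them. Each cylinder keeps its image, and the cylinders may be as small as we like. So the resulting map $u_1$ is finely close to $u$. For small $\theta$, both $\dd(u,u_1)$ and $\int_{\{J_{u_1}=0\}}|Du_1|^p$ are arbitrarily small.

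Apply the same construction to $u_1^{-1}$, and call the result $u_2^{-1}$. Then $\dd(u_1,u_2)$ and the second term of $\D(u_2)$ are arbitrarily small. The map $u_2$ equals $u_1$ outside the preimages of the new cylinders. On these preimages $\int|Du_2|^p$ is small, by the last term of~\eqref{local}. So the first term of $\D(u_2)$ is small as well.
\end{proof}

\section{Smooth approximation of bi-Lipschitz maps}\label{sec:smooth}

In this section $p$ and $q$ are arbitrary finite exponents. It is enough to construct diffeomorphisms. Indeed, the affine interpolation of a diffeomorphism on a sufficiently fine Whitney triangulation is finely close to it together with its differential, and is a homeomorphism by (F1). As in~\cite{Vaisala,Kiikka,OA1}, the uniform bounds come from using only finitely many local models.

\begin{proof}[Proof of Theorem~\ref{bilip}]
Take $\W$ as in Definition~\ref{def:whitney}, with $s$ small and fixed. Colour the cubes with an absolute number $M$ of colours, so that the cubes $5Q$ of one colour are disjoint. To \emph{normalize} a map at a cube $Q$ of centre $x_Q$ and side $l$ means to pass from $f$ to $(f(x_Q+l\,\cdot)-y_Q)/l$, where $y_Q\in l\Z^3$ is nearest to $u(x_Q)$. The changes of normalization between nearby cubes form a finite set depending only on $L$. We use constants $\delta\ll\delta_0\ll\dots\ll\delta_M\ll1/L$, depending only on $L$ and chosen from right to left, with $\delta$ dyadic.

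\step{I}{The good cubes.}
Call $Q$ \emph{good} if, on $20Q$, we have $m=h$ and $|u-A|\le\delta h$ for some $L$ bi-Lipschitz affine map $A$. Fix $\chi\in C_c^\infty((-2,2)^3)$ such that $\sum_{z\in\Z^3}\chi(x-z)A(z)=A(x)$ for all affine $A$. A product of tent functions, convolved with an even mollifier, will do. Let $y_z\in\delta h\Z^3$ be nearest to $u(hz)$, and put
\[
v_0(x)=\sum_z\chi(x/h-z)\,y_z\,.
\]
For a good cube $Q$ we have
\begin{equation}\label{spline}
|v_0-A|+h|Dv_0-DA|\le C\delta h\qquad\text{on }2Q\,.
\end{equation}
In particular $v_0$ is a local diffeomorphism there.

\step{II}{The other cubes.}
Let $O_k$ be the union of the interiors of the cubes $(1+2^{-k})Q$, with $Q$ good or of colour at most $k$. We construct local diffeomorphisms $v_k$ on $O_k$, equal to $v_0$ on the good cubes, with $|v_k-u|\le\delta_km$. We also require the normalized restrictions of $v_k$ to the sets $O_k\cap5Q$, $Q\in\W$, to lie in a finite family depending only on $L$. For $k=0$ this holds because the coefficients were rounded.

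Let $Q$ have colour $k+1$ and not be good, and normalize at $Q$. Let $K$ be the intersection of $2Q$ with the union of the closed cubes $(1+2^{-k-1})\tilde Q$, where $\tilde Q$ is good or has colour at most $k$. Fix an open set $O$ with $K\subseteq O\subset\subset O_k\cap\operatorname{int}3Q$. Only finitely many configurations of these sets occur.

By the Arzel\`a--Ascoli theorem, $u$ is $\delta_0$-close on $5Q$ to a member $f$ of a fixed finite family of $L$ bi-Lipschitz embeddings. The local homeomorphism $f^{-1}\circ v_k$ is $CL\delta_k$-close to the identity on a fixed neighbourhood of $\overline O$. Two points with the same image would lie in a small ball on which the degree is one, so this map is injective on $O$. By Theorem~\ref{ek}, it agrees near $K$ with a homeomorphism $\Theta$ supported in $O$ and close to the identity.

Now apply Theorem~\ref{moise} to $f\circ\Theta$ on $\operatorname{int}3Q$. We obtain a smooth embedding equal to $v_k$ near $K$. If $\delta_k$ is small enough in terms of $\delta_{k+1}$ and $L$, this embedding is within $\delta_{k+1}m$ of $u$ after undoing the normalization. We make this choice once for each of the finitely many triples formed by the configuration, the restriction of $v_k$, and $f$. Define $v_{k+1}$ by these embeddings on the new cubes $(1+2^{-k-1})Q$, and by $v_k$ on the rest of $O_{k+1}$. This completes the induction.

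\step{III}{Convergence.}
The map $v_M$ is defined on all of $\Omega$. By finiteness, $|Dv_M|+|(Dv_M)^{-1}|\le C(L)$. We now undo the rounding, setting
\[
v^h=v_M+\sum_z\chi(\cdot/h-z)\big(u(hz)-y_z\big)\,,
\]
where the sum runs over the terms supported in the union of the good cubes. On those cubes~\eqref{spline} still holds for $v^h$. So $v^h$ is a local diffeomorphism with bounds of the same kind. By (F1) it is a diffeomorphism onto $\Delta$, and it is finely close to $u$.

In particular $v^h$ has the boundary values of $u$. This makes it globally $L'(L)$ bi-Lipschitz: if a segment leaves $\Omega$, or $\Delta$, split it at its first and last boundary points.

Let $u$ be differentiable at $x$. For small $h$, all the cubes within distance $10h$ of $x$ are good, and hence $Dv^h(x)\to Du(x)$ as $h\to0$. This convergence is locally uniform on every open set where $u$ is smooth. Dominated convergence gives $Dv^h\to Du$ in $L^p$. For the inverses,
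\[
\int_\Delta|D(v^h)^{-1}-Du^{-1}|^q\le C(L)\int_\Omega|(Dv^h)^{-1}-Du^{-1}\circ v^h|^q\,.
\]
Both matrices on the right converge to $(Du)^{-1}$ in $L^q$. For the second one, approximate $Du^{-1}$ by continuous functions, and use that the maps $v^h$ are uniformly bi-Lipschitz and converge uniformly to $u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{smooth}]
For $j\in\Z$ let $V_j=\{x\in\Omega:\ 2^{-j-1}<\dist(x,\partial\Omega)<2^{-j+1}\}$. The map $u$ is bi-Lipschitz on each $V_j$. Apply Theorem~\ref{bilip} on the disjoint sets $V_j$ with $j$ odd, keeping the boundary values and using summable errors. We obtain a locally bi-Lipschitz homeomorphism $u_1$. It is a diffeomorphism away from the compact sets $K_j=\{x\in\Omega:\ \dist(x,\partial\Omega)=2^{-j}\}$, $j$ even.

For $j$ even, let $v^h$ be the approximations of $u_1$ on $V_j$ constructed above. Let $\zeta\in C_c^\infty(V_j)$ equal $1$ near $K_j$. Since $v^h\to u_1$ in $C^1_{\rm loc}(V_j\setminus K_j)$, the map $\zeta v^h+(1-\zeta)u_1$ is a local diffeomorphism for small $h$. By (F1) it is a diffeomorphism of $V_j$ onto $u_1(V_j)$. The argument of Step~III shows that it converges to $u_1$ in all four norms of~\eqref{approx}. Choosing $h=h(j)$ small enough for each even $j$, we obtain the required diffeomorphism.
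\end{proof}

\begin{thebibliography}{99}

\bibitem{Ball} J. M. Ball, Singularities and computation of minimizers for variational problems, in \emph{Foundations of Computational Mathematics}, London Math. Soc. Lecture Note Ser. {\bf 284} (2001), 1--20.

\bibitem{Bethuel} F. Bethuel, The approximation problem for Sobolev maps between two manifolds, Acta Math. {\bf 167} (1991), 153--206.

\bibitem{Bing} R. H. Bing, An alternative proof that $3$-manifolds can be triangulated, Ann. of Math. {\bf 69} (1959), 37--65.

\bibitem{CDV} D. Campbell, L. D'Onofrio and T. V\'itek, Diffeomorphic approximation of piecewise affine homeomorphisms, arXiv:2507.02854.

\bibitem{CHT} D. Campbell, S. Hencl and V. Tengvall, Approximation of $W^{1,p}$ Sobolev homeomorphism by diffeomorphisms and the signs of the Jacobian, Adv. Math. {\bf 331} (2018), 748--829.

\bibitem{DP} S. Daneri and A. Pratelli, Smooth approximation of bi-Lipschitz orientation-preserving homeomorphisms, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 31} (2014), 567--589.

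\bibitem{DHS} L. D'Onofrio, S. Hencl and R. Schiattarella, Bi-Sobolev homeomorphism with zero Jacobian almost everywhere, Calc. Var. Partial Differential Equations {\bf 51} (2014), 139--170.

\bibitem{EK} R. D. Edwards and R. C. Kirby, Deformations of spaces of imbeddings, Ann. of Math. {\bf 93} (1971), 63--88.

\bibitem{FF} H. Federer and W. H. Fleming, Normal and integral currents, Ann. of Math. {\bf 72} (1960), 458--520.

\bibitem{Hencl} S. Hencl, Ball--Evans approximation problem: recent progress and open problems, arXiv:2502.01336.

\bibitem{HMPS} S. Hencl, G. Moscariello, A. Passarelli di Napoli and C. Sbordone, Bi-Sobolev mappings and elliptic equations in the plane, J. Math. Anal. Appl. {\bf 355} (2009), 22--32.

\bibitem{HP} S. Hencl and A. Pratelli, Diffeomorphic approximation of $W^{1,1}$ planar Sobolev homeomorphisms, J. Eur. Math. Soc. {\bf 20} (2018), 597--656.

\bibitem{HV} S. Hencl and B. Vejnar, Sobolev homeomorphism that cannot be approximated by diffeomorphisms in $W^{1,1}$, Arch. Ration. Mech. Anal. {\bf 219} (2016), 183--202.

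\bibitem{IKO} T. Iwaniec, L. V. Kovalev and J. Onninen, Diffeomorphic approximation of Sobolev homeomorphisms, Arch. Ration. Mech. Anal. {\bf 201} (2011), 1047--1067.

\bibitem{Kiikka} M. Kiikka, Diffeomorphic approximation of quasiconformal and quasisymmetric homeomorphisms, Ann. Acad. Sci. Fenn. Ser. A I Math. {\bf 8} (1983), 251--256.

\bibitem{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational Essays on Topological Manifolds, Smoothings, and Triangulations}, Princeton University Press, 1977.

\bibitem{Moise} E. E. Moise, \emph{Geometric Topology in Dimensions 2 and 3}, Springer, 1977.

\bibitem{Munkres} J. Munkres, Obstructions to the smoothing of piecewise-differentiable homeomorphisms, Ann. of Math. {\bf 72} (1960), 521--554.

\bibitem{OA1} OpenAI, Strong diffeomorphic approximation in three dimensions for $1\le p\le2$, preprint (2026), github.com/openai/math.

\bibitem{OA2} OpenAI, Strong diffeomorphic approximation in three dimensions for $p>2$, preprint (2026), github.com/openai/math.

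\bibitem{Pratelli} A. Pratelli, On the bi-Sobolev planar homeomorphisms and their approximation, Nonlinear Anal. {\bf 154} (2017), 258--268.

\bibitem{Stallings} J. Stallings, The piecewise-linear structure of Euclidean space, Proc. Cambridge Philos. Soc. {\bf 58} (1962), 481--488.

\bibitem{Vaisala} J. V\"ais\"al\"a, Piecewise linear approximation of lipeomorphisms, Ann. Acad. Sci. Fenn. Ser. A I Math. {\bf 3} (1977), 377--383.

\end{thebibliography}

\end{document}
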